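\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\q}{\quad}
\newcommand{\bs}{\par\bigskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\sk}{\par\smallskip}
\newcommand{\bsn}{\par\bigskip\noindent}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\msum}{\hbox{$\sum$}}
\newcommand{\mopl}{\hbox{$\bigoplus$}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\les}{\leqslant}
\newcommand{\ges}{\geqslant}
\newcommand{\bl}{\bigl}
\newcommand{\br}{\bigr}
\begin{document}
\title[Linear components in pencils]
{Sharp bounds for the number of linear components in a pencil of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
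\begin{abstract} We bound the total number of hyperplanes contained in the members of a pencil of complex projective hypersurfaces of degree $d$. Hyperplanes are counted with multiplicities, and the base scheme may have arbitrary singularities. For plane curves the number is at most $3d+k$, where $k$ is the largest number of lines in one member, unless the pencil is composed with a pencil of lines. Hence it is at most $4d$, and this value occurs only for the Hesse pencil. The bound drops to $3d$ if the lines in each member are concurrent, and this is optimal for every $d\ge 2$. For an essential pencil in a projective space of dimension at least three the bound is also $3d$, which is optimal for every even $d\ge 4$. The proof combines the intersection forms on a resolution of the base points with a balanced Hermitian metric.
\end{abstract}
\maketitle
\ms\centerline{\bf Introduction}
\bsn
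Let $F,G\in\C[x_1,\dots,x_n]$ be coprime homogeneous polynomials of degree $d$, where $n\ges 3$. They define a pencil of divisors
$$C_t:=\{t_0F+t_1G=0\}\subset Y:=\PP^{n-1}\q\q(t=[t_0:t_1]\in\PP^1).$$
The pencil is called {\it essential\/} if there is no linear coordinate system in which $F$ and $G$ are both independent of one variable. Let $L_t\les C_t$ be the sum of the hyperplanes contained in $C_t$, each taken with its multiplicity in $C_t$. Put
$$\La:=\msum_{t\in\PP^1}\deg L_t,\q\q k:=\max\nolimits_t\,\deg L_t\les d.$$
We are interested in the best constant $c$ with $\La\les cd$ for all essential pencils. It turns out to be $4$ in the plane and $3$ in space.
\msn
{\bf Theorem~1.} {\it For an essential pencil with $n=3$, the following hold.
\sk\noindent
{\rm(i)} $\La\les 3d+k$. In particular $\La\les 4d$, and $\La=4d$ if and only if the pencil is projectively equivalent to the Hesse pencil, spanned by $x^3+y^3+z^3$ and $xyz$.
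\sk\noindent
{\rm(ii)} $\La\les 3d$ if no member contains three non-concurrent lines.
\sk\noindent
{\rm(iii)} At most $3d-3$ members contain a line.}
\msn
{\bf Theorem~2.} {\it For an essential pencil with $n\ges 4$, we have $\La\les 3d$.}
\ms
The bounds (ii) and (iii) are attained for every $d\ges 2$, and that of Theorem~2 for $n=4$ and every even $d\ges 4$, see (2.5) below. For $n=3$ and a fixed $d\ges 4$, the maximum of $\La$ thus lies between $3d$ and $4d-1$. We do not determine its exact value.
\sk
Both theorems come from one quadratic estimate. By a {\it configuration\/} we mean a finite sum $D=\sum_tD_t$ of divisors with $0\les D_t\les L_t$. Write $D=\sum_He_HH$ with $e_H>0$, and let $\ell_H$ be an equation of $H$ in the space $U$ of linear forms. Set
$$d_t:=\deg D_t,\q N:=\msum_t\,d_t,\q N_W:=\msum_{\ell_H\in W}\,e_H\q(W\subset U),$$
and let $r_t$ be the dimension of the span of the equations of the components of $D_t$. We say that $D$ is {\it stable\/} if $N_W<(N/n)\dim W$ for every subspace $W\ne 0,U$.
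\msn
{\bf Theorem~3.} {\it Every stable configuration satisfies}
$$\Bigl(1-\frac2n\Bigr)N^2\les dN+\sum_{D_t\ne 0}\Bigl(1-\frac2{r_t}\Bigr)d_t^2.$$
\sk
Earlier work is mostly about {\it completely reducible\/} members (those with $L_t=C_t$), since these govern the resonance varieties of hyperplane arrangements, see \cite{LY}, \cite{FY}. Their number is at most $4$ for $n=3$ by \cite{St}, \cite{Yu}, and at most $3$ for $n\ges 4$ by \cite{PY}. Theorems~1 and 2 say that the same bounds hold when {\it every\/} member is counted, with weight $(\deg L_t)/d$. The equality case of Theorem~1\,(i) includes Yuzvinsky's conjecture that only the Hesse pencil has four completely reducible members. (For nets a proof was announced in \cite{BK}. It is not used here.)
\sk
For hyperplanes in arbitrary members one has the estimate for invariant hyperplanes of a foliation in \cite{PY}. It gives at most $6d-6$ distinct lines for $n=3$, and at most $4d-4$ distinct planes for $n=4$ if the Gauss map is dominant. The bounds in \cite{Ru}, \cite{Vi} allow components of any degree, but are quadratic in $d$.
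\sk
If each $D_t$ is a single hyperplane, Theorem~3 is essentially a consequence of the inequalities of Miyaoka--Yau type in \cite{Hi}, \cite{La}, \cite{BP1}, and the same is true of Theorem~1\,(iii). Balanced Hermitian metrics (\cite{KN}, \cite{Ba}, \cite{Fo}) were applied to such inequalities by de Borbon and Panov \cite{BP2}, and to incidence problems in \cite{DGOS}. We add two things to this method. First, the pairs of hyperplanes in the same member, about which the base points give no information, are collected into a sum of squares, see (2.1.3). Second, multiplicities at base points are replaced by vectors in the intersection space of a resolution, so that multiple components and infinitely near base points need no separate treatment.
\sk
Section~1 contains the construction of these vectors and the estimates needed for stability. The theorems are deduced in Section~2, which ends with examples.
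\bs\bs
\vbox{\centerline{\bf 1. Intersection forms at the base points}
\bsn
We attach Euclidean vectors to the components of the members, and use them to control the hyperplanes containing a given linear subspace.}
\msn
{\bf 1.1.~Resolution of a general plane section.} Fix a configuration $D$. Choose a general plane $Y'\subset Y$ (so $Y'=Y$ if $n=3$). The restrictions of $F,G$ to $Y'$ are coprime, and $Y'$ misses every intersection of hyperplanes of $D$ having codimension at least $3$. Let $B\subset Y'$ be the finite set of base points. For each $p\in B$ we can then choose a subspace $U_p\subset U$ such that
$$\dim U_p=2,\q\ell_H\in U_p\,\,\hbox{ for every component $H$ of $D$ containing $p$.}
\leqno(1.1.1)$$
\sk
Let $\si:X\to Y'$ be a composition of point blow-ups over $B$ such that the pencil defines a morphism $\rho:X\to\PP^1$. There is a $\si$-exceptional divisor $Z$, independent of $t$, with
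$$\si^*(C_t|_{Y'})=\rho^*(t)+Z.
\leqno(1.1.2)$$
A divisor on $X$ is called {\it vertical\/} if each of its components lies in a fiber of $\rho$. A divisor on $Y'$ is called vertical if each of its components lies in a member of the pencil.
\sk
Let $E_p$ be the real vector space spanned by the exceptional curves over $p\in B$. The negative of the intersection form is an inner product $\lan\,,\ran$ on $E_p$. Take the orthogonal decomposition
$$E_p=V_p\oplus V'_p,$$
where $V'_p$ is spanned by the vertical exceptional curves. For a divisor $A$ on $Y'$ with strict transform $\widetilde A$, write
$$\si^*A=\widetilde A+\msum_p\,\ep_p(A),\q\q\ep_p(A)=v_p(A)+v'_p(A)\in V_p\oplus V'_p.
\leqno(1.1.3)$$
This gives an additive map $A\mapsto v(A):=(v_p(A))_p$ to the orthogonal sum $V:=\mopl_{p\in B}V_p$. For a divisor on $Y$ we use the same notation for the vectors of its restriction to $Y'$.
\msn
{\bf 1.2.~Positivity.} All that is needed about the base scheme is contained in the next statement.
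\msn
{\bf Lemma~1.2.} {\it Let $A,A'$ be effective vertical divisors on $Y'$, and let $p\in B$.
\sk\noindent
{\rm(a)} $v_p(A)=0$ if $p\notin A$.
\sk\noindent
{\rm(b)} $\lan v_p(A),v_p(A')\ran\ges 0$.
\sk\noindent
{\rm(c)} $\lan v(A),v(A')\ran=\deg A\,\deg A'$ if $A,A'$ are supported in two different members.
\sk\noindent
{\rm(d)} The vector $f=(f_p)_p:=v(C_t)$ is independent of $t$, and $\lan v(A),f\ran=d\deg A$.}
\msn
{\it Proof.} Assertion (a) is clear. By additivity we may assume that $A$ is supported in one member $C_t$. Following \cite{Mu}, consider the real divisor
$$\widehat A:=\si^*A-\msum_p\,v_p(A)=\widetilde A+\msum_p\,v'_p(A).$$
We claim that it is effective and supported in $\rho^{-1}(t)$. For a vertical exceptional curve $E$ over $p$, we have
$$\lan v'_p(A),E\ran=\lan\ep_p(A),E\ran=\widetilde A\cdot E\ges 0,
\leqno(1.2.1)$$
and this number is zero unless $\rho(E)=t$. Since curves in different fibers are orthogonal, $v'_p(A)$ is supported in $\rho^{-1}(t)$. Write $v'_p(A)=w^+-w^-$ with $w^{\pm}$ effective and without common components. By (1.2.1),
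$$0\les\lan v'_p(A),w^-\ran=-w^+\!\cdot w^--\|w^-\|^2.$$
Hence $w^-=0$, and the claim follows.
\sk
For any exceptional curve $E$ over $p$ we have $\lan v_p(A),E\ran=\widehat A\cdot E$. This is zero if $E$ is vertical, and it is non-negative otherwise by the claim. As $\ep_p(A')$ is effective, we get
$$\lan v_p(A),v_p(A')\ran=\lan v_p(A),\ep_p(A')\ran\ges 0,$$
which is (b). In the situation of (c), the divisors $\widehat A$ and $\widehat{A'}$ lie in different fibers, so that
$$0=\widehat A\cdot\widehat{A'}=\deg A\,\deg A'-\lan v(A),v(A')\ran.$$
Finally, (1.1.2) shows that $v(C_t)$ is the orthogonal projection of $Z$ to $V$. The last equality in (d) is then (c) with $A'$ a member different from $C_t$. Lemma~1.2 is thus proved.
\msn
{\bf Corollary~1.2.} {\it We have $\|v(D_t)\|^2\les d\,d_t$ for every $t$.}
\ms
Indeed, the difference of the two sides is $\lan v(D_t),v(C_t-D_t)\ran$ by (d), and (b) applies.
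\msn
{\bf 1.3.~Hyperplanes through a point.} Essentiality enters through the following estimate.
\msn
{\bf Lemma~1.3.} {\it Assume the pencil is essential. For $y\in Y$, put $m:=\min_t{\rm mult}_yC_t$. Then $m\les d-1$, and every configuration satisfies}
$$\msum_{H\ni y}\,e_H\les d+m\les 2d-1.
\leqno(1.3.1)$$
\msn
{\it Proof.} Take coordinates with $y=[0:\dots:0:1]$, and write
$$F=\msum_{i=m}^d\,F_i\,x_n^{d-i},\q G=\msum_{i=m}^d\,G_i\,x_n^{d-i},$$
where $F_i,G_i$ are forms of degree $i$ in $x_1,\dots,x_{n-1}$, and $(F_m,G_m)\ne(0,0)$. Since the pencil is essential, $m<d$. There is $j$ such that the form $J:=F_mG_j-F_jG_m$ is non-zero. Otherwise $F_mG=G_mF$, so that $F$ divides $F_m$ and $G$ divides $G_m$, which is impossible as $m<d$.
\sk
If $H$ is a component of $D_t$ containing $y$, then $\ell_H$ does not involve $x_n$. Hence $\ell_H^{e_H}$ divides $t_0F_i+t_1G_i$ for all $i$, and therefore divides $J$. As $\deg J\les m+d$, we obtain (1.3.1).
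\msn
{\bf 1.4.~Hyperplanes containing a linear subspace.} A stronger estimate is available for large configurations.
\msn
{\bf Lemma~1.4.} {\it Assume $N>3d$. If a subspace $W\subset U$ does not contain all the $\ell_H$, then $N_W<N/2$.}
\msn
{\it Proof.} Let $D_W$ be the part of $D$ whose equations lie in $W$, and let $N_{t,W}$ be the degree of the corresponding part of $D_t$. Let $T$ be the set of $t$ with $N_{t,W}<d_t$. We first show
$$N_W-N_{t,W}\les d\q\q(t\in T).
\leqno(1.4.1)$$
Take a component $H$ of $D_t$ with $\ell_H\notin W$, and let $p\in B\cap H$. By (1.1.1) we have $\dim U_p\cap W\les 1$, so at most one component of $D_W$ contains $p$. Thus $v_p(D_W)=v_p(A)$ for a divisor $A$ with $0\les A\les C_s$ for some $s$. Applying Lemma~1.2\,(b) to $H$ and $C_s-A$, we get
$$\lan v_p(H),v_p(D_W)\ran\les\lan v_p(H),f_p\ran.$$
Summation over $p$ gives $\lan v(H),v(D_W)\ran\les d$ by (a) and (d). The left-hand side is at least $N_W-N_{t,W}$ by (b) and (c). So (1.4.1) holds.
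\sk
Suppose now $N_W\ges N/2$. Then $x:=N_W-d>d/2$. By (1.4.1) we have $x\les N_{t,W}<d$ for $t\in T$, and $T$ is non-empty. Hence $|T|\,x\les N_W=d+x$, and so $|T|\les 2$. It follows that
$$N=N_W+\msum_{t\in T}\,(d_t-N_{t,W})\les d+x+2(d-x)<3d.$$
This contradiction proves Lemma~1.4.
\msn
{\bf 1.5.~Balanced metrics.} Given a Hermitian inner product on $U$, let $\pi_W$ be the orthogonal projector onto a subspace $W$, and put $\pi_H:=\pi_{\C\ell_H}$. Let $\hh$ be the real vector space of Hermitian endomorphisms of $U$ of trace zero, with $\lan P,P'\ran:=\Tr\,PP'$. Define
$$P_H:=\pi_H-\tfrac1n\,I\in\hh,\q\q c(H,H'):=\Tr\,\pi_H\pi_{H'}\in[0,1].$$
Then
$$\lan P_H,P_{H'}\ran=c(H,H')-\tfrac1n,\q\q 1-c(H,H')=\frac{\|\ell_H\wedge\ell_{H'}\|^2}{\|\ell_H\|^2\,\|\ell_{H'}\|^2}.
\leqno(1.5.1)$$
The next lemma is well known, see \cite{KN}, \cite{Ba}, \cite{Fo}. We recall the argument, since real weights will be needed. (Stability is defined for these by the same inequalities.)
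\msn
{\bf Lemma~1.5.} {\it If a finite set of hyperplanes with positive real weights $e_H$ is stable, then $\sum_He_HP_H=0$ for some Hermitian inner product on $U$.}
\msn
{\it Proof.} Start with any inner product, and consider $\Phi(g):=\sum_He_H\log\|g\ell_H\|$ on ${\rm SL}(U)$. Its derivative at $g$ along the path $e^{sP}g$ with $P\in\hh$ is $\lan P,\sum_He_HP_{gH}\ran$, where $gH$ has equation $g\ell_H$. If $\Phi$ has a minimum at $g$, the pull-back of the inner product by $g$ is therefore as required.
\sk
By polar decomposition it suffices to show that $\Phi(e^P)\to\infty$ along a subsequence of any sequence of $P\in\hh$ with $\|P\|\to\infty$. Let $s_1\ges\dots\ges s_n$ be the eigenvalues of $P$. We may assume that the corresponding orthonormal eigenbases converge to a basis $b_1,\dots,b_n$. If the first non-zero coordinate of $\ell_H$ in this basis has index $j$, then $\log\|e^P\ell_H\|-s_j$ is bounded below. With $W_j$ the span of $b_{j+1},\dots,b_n$, summation by parts gives
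$$\Phi(e^P)\ges\msum_{j=1}^{n-1}\,(s_j-s_{j+1})\bl(\tfrac{n-j}nN-N_{W_j}\br)-{\rm const}.$$
The right-hand side tends to infinity by stability, and Lemma~1.5 follows.
\bs\bs
\vbox{\centerline{\bf 2. Proof of Theorems~1, 2 and 3}
\bsn
We establish an identity valid for every Hermitian metric, and then choose the metric according to the configuration.}
\msn
{\bf 2.1.~Proof of Theorem~3.} Let $D$ be any configuration, and take any Hermitian inner product on $U$. Put
$$\mu_t:=\msum_{H\subset D_t}\,e_HP_H,\q\q\mu:=\msum_t\,\mu_t.$$
For $p\in B$ and a component $H$ of $D$ containing $p$, set $\nu_{p,H}:=\pi_H-\tfrac12\pi_{U_p}\in\hh$. Define
$$\aligned R_p&:=\msum_{H\ni p}\,e_H\,v_p(H)\otimes\nu_{p,H}\in V_p\otimes\hh,\\
\Delta&:=\msum_t\,\msum_{H,H'\subset D_t}\,e_He_{H'}\bl(1-c(H,H')\br)\lan v(H),v(H')\ran.\endaligned$$
Every term of $\Delta$ is non-negative by Lemma~1.2\,(b).
\msn
{\bf Proposition~2.1.} {\it With this notation,}
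$$\aligned&\bl(1-\tfrac2n\br)\bl(N^2-\msum_t\,d_t^2\br)+2\,\msum_p\,\|R_p\|^2+2\Delta\\
&\q\q=\msum_t\,\|v(D_t)\|^2+2\|\mu\|^2-2\,\msum_t\,\|\mu_t\|^2.\endaligned
\leqno(2.1.1)$$
\msn
{\it Proof.} We compute in two ways the norm of the tensor
$$M:=\msum_t\,M_t\in V\otimes\hh,\q\hbox{where}\q M_t:=\msum_{H\subset D_t}\,e_H\,v(H)\otimes P_H.$$
Write $a:=N^2-\sum_td_t^2$ and $b:=\sum_t\|v(D_t)\|^2$. Lemma~1.2\,(c) gives
$$\|v(D)\|^2=a+b,\q\q\lan M_s,M_t\ran=\lan\mu_s,\mu_t\ran\q(s\ne t).
\leqno(2.1.2)$$
By (1.5.1) we have $\sum_t\|M_t\|^2=(1-\frac1n)b-\Delta$. Hence
$$\|M\|^2=\bl(1-\tfrac1n\br)b-\Delta+\|\mu\|^2-\msum_t\,\|\mu_t\|^2.
\leqno(2.1.3)$$
\sk
On the other hand, put $Q_p:=\frac12\pi_{U_p}-\frac1nI\in\hh$. If $p\in H$, then $\ell_H\in U_p$ by (1.1.1), and we get
$$P_H=Q_p+\nu_{p,H},\q\lan Q_p,\nu_{p,H}\ran=0,\q\|Q_p\|^2=\tfrac12-\tfrac1n.$$
By Lemma~1.2\,(a), the component of $M$ in $V_p\otimes\hh$ is thus the sum of the two orthogonal vectors $v_p(D)\otimes Q_p$ and $R_p$. Using (2.1.2), we obtain
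$$\|M\|^2=\bl(\tfrac12-\tfrac1n\br)(a+b)+\msum_p\,\|R_p\|^2.
\leqno(2.1.4)$$
Comparison of (2.1.3) with (2.1.4) gives (2.1.1), and Proposition~2.1 is proved.
\ms
Combined with Corollary~1.2, this implies
$$\bl(1-\tfrac2n\br)\bl(N^2-\msum_t\,d_t^2\br)\les dN+2\|\mu\|^2-2\,\msum_t\,\|\mu_t\|^2.
\leqno(2.1.5)$$
If $D$ is stable, we may assume $\mu=0$ by Lemma~1.5. For $D_t\ne 0$, the Hermitian endomorphism $\mu_t+(d_t/n)I$ has trace $d_t$ and rank $r_t$. The Cauchy--Schwarz inequality for its eigenvalues gives
$$\|\mu_t\|^2\ges\bl(\tfrac1{r_t}-\tfrac1n\br)d_t^2.$$
Substituting this in (2.1.5), we arrive at Theorem~3.
\msn
{\bf 2.2.~Proof of the inequalities in Theorem~1.} Let $n=3$. For a stable configuration Theorem~3 reads
$$N^2\les 3dN+\msum_{r_t=3}\,d_t^2-3\,\msum_{r_t=1}\,d_t^2.
\leqno(2.2.1)$$
Any configuration with $N>3d$ is stable. Indeed, $e_H\les d<N/3$ for each line, and the lines through a point have total weight less than $2d<2N/3$ by Lemma~1.3. Since $\sum_td_t^2\les kN$, we conclude from (2.2.1) that $N\les 3d+k$ for every configuration, and that $N\les 3d$ if all the $r_t$ are at most $2$. Applying this to finite sums of the $L_t$, we see that $\La$ is finite and satisfies the inequalities in (i) and (ii).
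\sk
For (iii), note that $d\ges 2$, since the pencil is essential. Suppose that $N:=3d-2$ members contain a line. Choose one line in each of them, with coefficient $1$. The resulting configuration violates (2.2.1), so it is not stable. As $1<N/3$, some point $y$ lies on at least $2N/3>2d-2$ of the chosen lines. By Lemma~1.3 every member then has multiplicity at least $d-1$ at $y$. If a member contains a line missing $y$, the residual curve has degree $d-1$ and multiplicity $d-1$ at $y$, so it is a union of lines through $y$. Thus each of the $3d-2$ members contains a line through $y$. This contradicts (1.3.1), since $3d-2>2d-1$. So (iii) holds.
\msn
{\bf 2.3.~The case $\La=4d$.} The Hesse pencil has four triangles, so that $\La=12=4d$. Conversely, assume $n=3$ and $\La=4d$, and take $D=\sum_tL_t$. By (2.2.1) we have $\sum_td_t^2\ges dN$, so every non-zero $d_t$ equals $d$. Hence $D$ is the sum of four completely reducible members, which we denote by $C_1,\dots,C_4$. Choose the metric so that $\mu=0$. The first term of (2.1.1) is then $4d^2$, and $\sum_t\|v(D_t)\|^2=4\|f\|^2=4d^2$. Therefore
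$$R_p=0\q(p\in B),\q\q\Delta=0,\q\q\mu_1=\dots=\mu_4=0.
\leqno(2.3.1)$$
\msn
{\bf Lemma~2.3.} {\it The $C_i$ are reduced, and $c(H,H')=\frac13$ for any lines $H\subset C_i$ and $H'\subset C_j$ with $i\ne j$.}
\msn
{\it Proof.} Let $p\in B$. Each $C_i$ contains a line through $p$. For distinct lines $H,H'$ of $D$ through $p$, Lemma~1.2 and $\Delta=0$ give
$$\lan v_p(H),v_p(H')\ran=\begin{cases}1&\hbox{if they lie in different members,}\\0&\hbox{if they lie in the same member.}\end{cases}
\leqno(2.3.2)$$
In particular $v_p(H)\ne 0$. If $p\in H\subset C_i$, contraction of $R_p=0$ with $v_p(H)$ yields
$$e_H\|v_p(H)\|^2\,\nu_{p,H}=-\msum_{H'\ni p,\,H'\not\subset C_i}\,e_{H'}\,\nu_{p,H'}.
\leqno(2.3.3)$$
The right-hand side depends only on $i$ and $p$. Since $\|\nu_{p,H}\|^2=\frac12$, it determines $\nu_{p,H}$, and hence $H$. So $C_i$ has exactly one line $H_i$ through $p$, and $f_p=e_{H_i}v_p(H_i)$.
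\sk
By (2.3.2) we now have $\|f_p\|^2=e_{H_i}e_{H_j}$ for all $i\ne j$, so the four multiplicities coincide. Any two lines in different members meet at a base point. Thus all the $e_H$ are equal to one integer $e$. On a general line the pencil defines a map $\PP^1\to\PP^1$ of degree $d$ having four fibers with $d/e$ points each. The Riemann--Hurwitz formula gives $4(d-d/e)\les 2d-2$, whence $e=1$.
\sk
Write $\nu_i:=\nu_{p,H_i}$ and $c_{ij}:=c(H_i,H_j)=\frac12+\lan\nu_i,\nu_j\ran$. Equation (2.3.3) has become $\nu_1+\dots+\nu_4=0$, and this implies
$$c_{12}=c_{34},\q c_{13}=c_{24},\q c_{14}=c_{23},\q c_{12}+c_{13}+c_{14}=1.
\leqno(2.3.4)$$
We next use the constancy of the cross-ratio of the four lines, as in \cite{KNP}. Let $a_iF+b_iG$ define $C_i$, and put $\delta_{ij}:=|a_ib_j-a_jb_i|$. As $C_i$ is smooth at $p$, the differential $a_i\,dF+b_i\,dG$ at a vector representing $p$ is an equation of $H_i$. From (1.5.1) and (2.3.4) we get
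$$(1-c_{12}):(1-c_{13}):(1-c_{14})=\delta_{12}\delta_{34}:\delta_{13}\delta_{24}:\delta_{14}\delta_{23}.$$
The three numbers on the left have sum $2$. So the $c_{ij}$ do not depend on $p$. Consequently $0=\lan\mu_i,\mu_j\ran=d^2(c_{ij}-\frac13)$ for $i\ne j$, and Lemma~2.3 is proved.
\ms
It remains to apply the dimension count for mutually unbiased bases, see \cite{WF}. Let $S_i\subset\hh$ be the span of the $P_H$ with $H\subset C_i$. The four spaces $S_i$ are mutually orthogonal by Lemma~2.3. Since $\mu_i=0$, we have
$$\msum_{H\subset C_i}\,\pi_H=\tfrac d3\,I.
\leqno(2.3.5)$$
So these projectors span $\R I\oplus S_i$, and $C_i$ contains three lines with independent equations. A linear combination of the corresponding three projectors has rank equal to the number of its non-zero coefficients. In particular $\dim S_i\ges 2$, and equality holds since $\dim\hh=8$. The three projectors therefore span $\R I\oplus S_i$, and this space contains no other projector of rank one. Thus $d=3$.
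\sk
By (2.3.5) the equations of the three lines of each $C_i$ are mutually orthogonal. Take an orthonormal basis $x,y,z$ of $U$ with $C_1=\{xyz=0\}$. By Lemma~2.3 each line of $C_2$ has an equation $x+\alpha y+\beta z$ with $|\alpha|=|\beta|=1$. Multiplying $y,z$ by numbers of modulus one, we may assume that one of them is $x+y+z$. Orthogonality forces the other two to be $x+\omega y+\omega^2z$ and $x+\omega^2y+\omega z$, with $\omega$ a primitive cube root of unity. The product of the three is $x^3+y^3+z^3-3xyz$. So we have the Hesse pencil, and the proof of Theorem~1 is complete.
\msn
{\bf 2.4.~Proof of Theorem~2.} Suppose there is a configuration with $N>3d$. By Lemma~1.3 its hyperplanes have no common point, so their equations span $U$. After restriction to a general $\PP^3\subset Y$, the forms $F,G$ remain coprime, and the equations remain pairwise non-proportional and span the linear forms. Only these properties are used below, so we may assume $n=4$. Lemma~1.4 gives
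$$N_W<N/2\q\q\hbox{for every subspace }\,W\ne U.
\leqno(2.4.1)$$
The configuration need not be stable, but the following is enough.
\msn
{\bf Lemma~2.4.} {\it There is a Hermitian inner product on $U$ with $\|\mu\|^2\les\sum_t\|\mu_t\|^2$.}
\msn
{\it Proof.} If $e_H<N/4$ for all $H$, then $D$ is stable by (2.4.1), and Lemma~1.5 applies. Assume that some component $H$ of some $D_t$ has $e:=e_H\ges N/4$. Put $e_0:=(N-e)/3$. Then
$$N/2-e\les e_0\les e.$$
Give $H$ the weight $e_0$ and keep the other weights, so that the total weight is $4e_0$. We claim that every subspace $W\ne 0,\,\C\ell_H,\,U$ has weight less than $e_0\dim W$. If $\dim W\les 2$, apply (2.4.1) to $W+\C\ell_H$. It shows that the hyperplanes other than $H$ with equations in $W$ have total weight less than $N/2-e\les e_0$, which gives the claim in this case. If $\dim W=3$, the weight is less than $N/2<N-e=3e_0$, since $e\les d<N/2$.
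\sk
Only finitely many strict inequalities are involved in the claim. So we get a stable system if the weight of $H$ is taken to be a number $e'$ slightly smaller than $e_0$. We may also assume $e+3e'>d$, since $e+3e_0=N$. Apply Lemma~1.5 to this system. With the original weights we then have $\mu=(e-e')P_H$. By (1.5.1),
$$\lan\mu_t,P_H\ran\ges e-\tfrac14d_t\ges\tfrac34(e-e')=\|\mu\|\,\|P_H\|.$$
Hence $\|\mu_t\|\ges\|\mu\|$, which proves Lemma~2.4.
\ms
For this metric (2.1.5) gives $N^2\les 2dN+\sum_td_t^2\les 3dN$, contrary to $N>3d$. Theorem~2 follows.
\msn
{\bf 2.5.~Examples.} The Hesse pencil gives equality in Theorem~3, with $N=12$ and $d_t=r_t=3$. The other bounds are attained by the following known pencils, see \cite{PY}, \cite{Ru}.
\sk
The Fermat pencil, spanned by $x^d-y^d$ and $y^d-z^d$, has three members consisting of $d$ concurrent lines, and its other members are smooth. So Theorem~1\,(ii) is sharp for all $d\ges 2$, and so is (iii) for $d=2$.
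\sk
For $d=m+1\ges 3$, consider Ruppert's net of curves
$$ax(y^m-z^m)+by(z^m-x^m)+cz(x^m-y^m)=0.$$
If $\zeta^m=1$, the lines $x=\zeta y$, $y=\zeta z$, $z=\zeta x$ are contained in the curves with $b=\zeta a$, $c=\zeta b$, $a=\zeta c$ respectively. These conditions define $3m$ distinct lines in the parameter plane. A general pencil in the net therefore has $3d-3$ members containing a line.
\sk
For $n=4$ and $d=2m\ges 4$, the three polynomials
$$(x_1^m-x_2^m)(x_3^m-x_4^m),\q(x_1^m-x_3^m)(x_2^m-x_4^m),\q(x_1^m-x_4^m)(x_2^m-x_3^m)$$
belong to one essential pencil, for which $\La=3d$.
\msn
{\bf Remark~2.5}\,(i). The use of a Hermitian metric reflects a real restriction on the ground field. In characteristic $p$, let $q$ be a power of $p$. The pencil spanned by $x^q-xz^{q-1}$ and $y^q-yz^{q-1}$ has $q+1$ completely reducible members. So no bound linear in $d$ holds there.
\msn
{\bf Remark~2.5}\,(ii). By Theorem~1\,(i), a plane pencil with $\La\ges(3+\ep)d$ has a member containing at least $\ep d$ lines, counted with multiplicities. We do not know whether such pencils exist for a fixed $\ep>0$ and arbitrarily large $d$.

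\end{document}
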